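\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{result}{Result}
\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}\newcommand{\PP}{\mathbb P}\newcommand{\Q}{\mathbb Q}
\newcommand{\1}{\mathbf 1}\newcommand{\eps}{\varepsilon}
\newcommand{\m}{\mathfrak m}\newcommand{\n}{\mathfrak n}\newcommand{\q}{\mathfrak q}
\newcommand{\K}{\mathcal K}\newcommand{\B}{\mathcal B}\newcommand{\D}{\mathcal D}
\newcommand{\W}{\mathcal W}\newcommand{\LL}{\mathcal L}
\newcommand{\step}[1]{\smallskip\noindent\textbf{Step #1.}}

\begin{document}
\title{Mott's law for the Anderson model at every small frequency}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the zero-temperature ac conductivity $\bar\sigma(\nu)$ of the Anderson model on $\Z^d$, $d\ge2$, at a Fermi energy in the region of complete localization where the density of states is positive. We prove that $\bar\sigma(\nu)$ lies between two positive multiples of $\nu^2(\log\frac1\nu)^{d+1}$ for every small $\nu$. For $d=2$ we prove Mott's full asymptotic formula, with an explicit constant. The previously known estimate, due to Klein, Lenoble and M\"uller, was an upper bound with the exponent $d+2$.
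\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
\subsection{Motivation and problem}
A disordered solid with localized states carries no direct current at zero temperature, but it absorbs energy from an alternating field. Mott \cite{Mott} predicted that the conductivity at small frequency $\nu$ is proportional to $\nu^2(\log\frac1\nu)^{d+1}$. To formulate the problem, let $d\ge2$ and consider the Anderson model
\[
H=A+V\quad\text{on }\ell^2(\Z^d),\qquad (A\psi)(x)=\sum_{x'\sim x}\psi(x').
\]
The $V_x$ are independent and have a common compactly supported density $\rho$ of bounded variation. The Fermi energy $E_F$ lies in the \emph{region of complete localization}. That is, there are an open interval $I_0\ni E_F$ and constants $s\in(0,1)$, $C,c>0$ with
\begin{equation}\label{loc}
\E\,|(H-\zeta)^{-1}(x,y)|^s\le Ce^{-c|x-y|}\qquad(\operatorname{Re}\zeta\in I_0,\ \operatorname{Im}\zeta\ne0).
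\end{equation}
These assumptions hold throughout. Let $\dot X=i[H,X_1]$, and define the velocity correlation measure by $\mathsf M(I\times I')=\E\langle\delta_0,\dot X\1_I(H)\dot X\1_{I'}(H)\delta_0\rangle$. It is finite, positive and symmetric. Following Klein, Lenoble and M\"uller \cite[Section 2 and Prop.\ 3.10]{KLM}, we study
\[
\bar\sigma(\nu)=\frac{\Sigma([0,\nu])}{\nu}=\frac\pi\nu\int_{E\le E_F<E'\le E+\nu}\frac{d\mathsf M(E,E')}{E'-E},
\]
where $\Sigma$ is their conductivity measure. They proved
\begin{equation}\label{klm}
\bar\sigma(\nu)\le C\nu^2\big(\log\tfrac1\nu\big)^{d+2}.
\end{equation}
The extra logarithm has a geometric origin. Mott counts pairs of resonating states whose separation lies near a sphere of radius of order $\log\frac1\nu$, whereas \eqref{klm} counts the whole ball. The authors of \cite{KLM} questioned Mott's restriction and gave arguments in favour of $d+2$. The problem is to decide which exponent is correct.

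\subsection{Goals and methods}
Our first goal is to express $\bar\sigma(\nu)$ through the Green function at the single energy $E_F$. We treat $h=\nu$ as a semiclassical parameter and use the idea of K\"uster \cite{Ku}. One inserts $h$-dependent functions into the Helffer--Sj\"ostrand formula, records how their derivatives enter, and replaces the operator by a local model at the price of an error $\mathrm O(h^\infty)$. In \cite{Ku} the model is a Euclidean operator, and the symbolic calculus limits the windows to width $h^\delta$, $\delta<\frac12$. Here the model is a finite torus, and \eqref{loc} permits windows much narrower than $h$. We obtain an asymptotic identity which counts pairs of sites with tunnelling amplitude of order $\nu$.

Our second goal is to evaluate this count for each individual $\nu$. The logarithm of the Green function behaves like a first-passage time, and we need the expected volume of a shell of bounded thickness around a large random ball. We obtain its order by comparing shells on all intermediate scales. In the plane we then show that the count cannot oscillate, using the fact that multiples of a solution of $H\psi=E_F\psi$ are again solutions.

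\subsection{Summary of main results}
We show below that the density of states is continuous on $I_0$. Let $\n$ be its value at $E_F$. We also show that the Green function $G$ at $E_F$ exists and that
\[
\gamma(y)=-\lim_{k\to\infty}\tfrac1k\,\E\log|G(0,ky)|
\]
extends to a norm on $\R^d$, the inverse localization length. Put
\[
\K=\{\gamma\le1\},\qquad \kappa=\frac{\pi(d+2)}{12}\,\n^2\int_\K y_1^2\,dy .
\]

\begin{result}[Theorem \ref{main}, Mott's exponent]
For every $d\ge2$ there are $C,\nu_0>0$ and, if $\n>0$, a constant $c>0$ such that
\[
c\,\nu^2\big(\log\tfrac1\nu\big)^{d+1}\le\bar\sigma(\nu)\le C\,\nu^2\big(\log\tfrac1\nu\big)^{d+1}\qquad\text{for all }\nu\in(0,\nu_0].
\]
\end{result}

\begin{result}[Theorem \ref{plane}, Mott's formula in the plane]
If $d=2$, then
\[
\lim_{\nu\to0}\frac{\bar\sigma(\nu)}{\nu^2(\log\frac1\nu)^3}=\kappa .
\]
\end{result}

In higher dimensions the constant can be seen, to any prescribed accuracy, on every sufficiently low frequency band whose endpoints have a large fixed ratio.

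\begin{result}[Theorem \ref{main}]
There is $\alpha>0$ such that, for small $\nu$ and $1\le R\le(\log\frac1\nu)^{1/2}$,
\[
\frac1R\int_{e^{-R}\nu}^{\nu}\frac{\bar\sigma(\omega)}{\omega^2(\log\frac1\omega)^{d+1}}\frac{d\omega}\omega=\kappa+\mathrm O(R^{-\alpha}).
\]
\end{result}

\subsection{Applications}
Let $V_x$ be uniform on $[-\lambda,\lambda]$. For large $\lambda$, \eqref{loc} holds at all energies \cite{AM}. The density of states is locally bounded below in the interior of the spectrum \cite{HM}. Hence the results hold with $\kappa>0$ for every $|E_F|<2d+\lambda$. For $d=2$ and fixed $q>1$, Result 2 also gives the absorption in a band:
\[
\Sigma((\nu,q\nu])\sim\int_\nu^{q\nu}3\kappa\,\omega^2\big(\log\tfrac1\omega\big)^3d\omega .
\]

\subsection{Previously known results}
A detailed heuristic derivation of Mott's law was given by Kirsch, Lenoble and Pastur \cite{KLP}. The conductivity measure was studied further in \cite{KM}. We know of no published improvement of \eqref{klm} and of no published lower bound of Mott's type. The proof of \eqref{klm} already combines the Helffer--Sj\"ostrand formula with Minami's estimate \cite{Mi}. The two-level picture that we justify is Mott's.

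Several other ideas are borrowed. Lyapunov norms for energies below the spectrum, where the Green function is positive, go back on the lattice to Zerner \cite{Ze}. Our Proposition \ref{shape} adapts arguments from first-passage percolation due to Talagrand \cite{Ta}, Alexander \cite{Al} and Tessera \cite{Te}. In that setting, Damron, Hanson and Lam \cite{DHL} bounded the boundary of the random ball at most times. The monotonicity for parallel sets in Proposition \ref{ren} is Kneser's \cite{Kn}. Using the solution instead of the potential as integration variable is in the spirit of Kunz and Souillard \cite{KS}. Section \ref{sec:plane} is a Mermin--Wagner argument \cite{MW}, in which singular sites are frozen by the method of Ioffe, Shlosman and Velenik \cite{ISV}.

\subsection{Discussion of methods and outlook}
For $d\ge3$ we do not prove that $\bar\sigma(\nu)/(\nu^2(\log\frac1\nu)^{d+1})$ converges. Bounded oscillations around $\kappa$ remain possible, because Section \ref{sec:plane} uses that points of $\Z^2$ have zero capacity. As in \cite{KLM}, our statements concern $\bar\sigma$ and not a density of $\Sigma$.

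\section{Preliminaries and Background}
\subsection{Notation}
We shift $\rho$ so that $E_F=0$, and take $\rho$ right-continuous. We write $|x|$ for the maximum norm, $\langle x\rangle=1+|x|$, and $B(x,r)$ for the lattice cube of radius $r$. On a torus, differences of sites are given by their shortest representatives. The set $\partial W$ consists of the sites of $W$ with a neighbour outside $W$. We put $G_\Lambda(\zeta)=(H_\Lambda-\zeta)^{-1}$, extended by zero, and omit $\zeta$ when it is $0$.

The symbols $\PP_W,\E_W$ denote integration over $(V_x)_{x\in W}$ and over any auxiliary independent variables, the rest of the potential being frozen. Bounds on $\PP_W$ hold for almost every frozen configuration and persist when $W$ is enlarged. An event holds \emph{with overwhelming probability} (w.o.p.) in a parameter $n$ if it fails with probability $\mathrm O(n^{-\infty})$. Constants $C,c>0$ may change from line to line.

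\subsection{Random operators}
Let $\Lambda$ be a finite subset of $\Z^d$ or of a torus, let $W\subset\Lambda$ and $E\in\R$. Almost surely, Schur's formula holds:
\begin{equation}\label{schur}
G_\Lambda(E)=G_{\Lambda\setminus W}(E)+U(E)\big(V_W-M(E)\big)^{-1}U(E)^T,\qquad M'(E)=U(E)^TU(E).
\end{equation}
Here $M(E)$ is the restriction of $E-A+AG_{\Lambda\setminus W}(E)A$ to $W$. The column $u_x$ of $U(E)$ equals $\delta_x$ on $W$ and solves $(H_\Lambda-E)u_x=0$ off $W$. Neither $M$ nor $U$ depends on $V_W$.

We use three published estimates. The first is the a priori bound \cite{AM}, \cite[Ch.\ 8]{AW}
\begin{equation}\label{apriori}
\E_{\{x,y\}}|G_\Lambda(\zeta)(x,y)|^{1/2}\le C,
\end{equation}
uniform in $\Lambda$ and $\zeta$. Infinite $\Lambda$ are allowed if $\zeta\notin\R$.

The second is Minami's lemma \cite{Mi,GV}. It says that the determinant of the block of $\operatorname{Im}G_\Lambda(\zeta)$ on two sites $x,y$ has $\E_{\{x,y\}}$-mean at most $\pi^2\|\rho\|_\infty^2$. Let $(E_j,\psi_j)$ be the real normalized eigenpairs of $H_\Lambda$. Taking $\zeta=ih$ and expanding the determinant gives
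\begin{equation}\label{minami}
\E_{\{x,y\}}\sum_{|E_j|,|E_k|\le2h}\Delta_{jk}(x,y)\le Ch^2,\qquad \Delta_{jk}(x,y)=\big(\psi_j(x)\psi_k(y)-\psi_j(y)\psi_k(x)\big)^2 .
\end{equation}

The third is Talagrand's convex distance inequality \cite[Thm.\ 4.1.1]{Ta} in the following form. Let $f$ be a function of independent variables. Suppose that for each $v$ there is a vector $a\ge0$ with $\|a\|_2\le\varsigma$ and $f(v')\le f(v)+\sum_{z:v'_z\ne v_z}a_z$ for all $v'$. Then
\begin{equation}\label{tal}
\PP(|f-\operatorname{med}f|\ge t)\le4e^{-t^2/4\varsigma^2}.
\end{equation}

\subsection{The Green function at the Fermi energy}
\begin{lem}\label{local}
Let $\operatorname{Re}\zeta\in I_0$. Let $\Lambda$ be a cube or torus containing $B(x,r+1)$, or $\Lambda=\Z^d$ if $\zeta\notin\R$. For $B=B(x,r)$, $y\in\Lambda$ and $W=B(x,r+1)\cup\{y\}$,
\[
\PP_W\big(|G_\Lambda(\zeta)(x,y)-G_B(\zeta)(x,y)|>e^{-cr}\big)\le Ce^{-cr}.
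\]
\end{lem}
\begin{proof}
Summing over edges with $u\in B$, $u'\notin B$, the resolvent identity at $\zeta$ gives
\begin{align*}
G_B(x,w)&=G_{\Z^d}(x,w)+\textstyle\sum G_{\Z^d}(x,u')G_B(u,w),\\
G_\Lambda(x,y)&=G_B(x,y)-\textstyle\sum G_B(x,u)G_\Lambda(u',y).
\end{align*}
By the first line, \eqref{loc}, \eqref{apriori} and Markov's inequality, $\max_{w\in\partial B}|G_B(x,w)|\le e^{-cr}$ outside an event of probability $Ce^{-cr}$. This extends to real $\zeta$ by Fatou's lemma, and the event depends only on $V_B$. Now apply \eqref{apriori} in the second line.
\end{proof}

Consequently $G(x,y)=\lim_nG_{B(0,n)}(x,y)$ exists almost surely. It is symmetric, covariant under translations, and solves $HG\delta_y=\delta_y$. By Fatou's lemma, \eqref{apriori} and Lemma \ref{local} hold for $G$. Together they give
\begin{equation}\label{decay}
\PP\big(|G(x,y)|>e^{t-c|x-y|}\big)\le Ce^{-c(t+|x-y|)}\qquad(t\ge0),
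\end{equation}
and the same on tori. For fixed finite $W$ the matrices $M$ in \eqref{schur} are tight in $\Lambda$ by \eqref{apriori}. Hence the block of $G$ on $W$ is almost surely invertible, and \eqref{schur} passes to the limit. In particular, $G$ is a rational function of $V_W$ which obeys the usual resolvent identity. Put
\[
T(x,y)=-\log|G(x,y)|,\qquad\beta_x=V_x-G(x,x)^{-1},\qquad\xi_x=\log\|G\delta_x\|\ge-C .
\]

\begin{lem}\label{poly}
Let $Q$ be a polynomial in $k$ of the variables $V_z$, affine in each. Let $\|Q\|$ be the largest modulus of a coefficient. Then $|Q|\le C^k\|Q\|$ almost surely, and $\PP(|Q|<e^{-t}\|Q\|)\le Cke^{-t/k}$.
\end{lem}
\begin{proof}
Since $\rho$ is bounded with compact support, the first claim is clear, and $\PP(|aV_z+b|<\eta\max(|a|,|b|))\le C\eta$. Substitute the variables one at a time. Each substitution lowers the largest coefficient by at most a factor $e^{-t/k}$, except with probability $Ce^{-t/k}$.
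\end{proof}

\begin{lem}\label{tails}
Each of the following events has $\PP_{B(z,2)}$-probability at most $Ce^{-ct}$:
\begin{enumerate}
\item[(a)] $T(z,z')>t$, where $z'=z$ or $z'\sim z$;
\item[(b)] $T(x,y)>T(x,z)+T(z,y)+t$, where $x,y$ are arbitrary;
\item[(c)] $|\beta_z-v|<e^{-t}$, where $v\in\R$ is arbitrary.
\end{enumerate}
The same holds in every cube containing $B(z,2)$.
\end{lem}
\begin{proof}
By Fatou's lemma it suffices to treat cubes. We use \eqref{schur} with sets $W\subset B(z,1)$. By \eqref{apriori}, $\|M\|$ and $|\det(V_W-M)|$ exceed $e^t$ with conditional probability at most $Ce^{-ct}$.

For $W=\{z\}$ we have $M=\beta_z$, which gives (a) for $z'=z$. Moreover,
\[
\frac{G(x,y)}{G(x,z)G(z,y)}=(V_z-\beta_z)\big(1+a(V_z-\beta_z)\big)
\]
with $a$ independent of $V_z$. The last factor has a coefficient of modulus at least $1/(1+|\beta_z|)$, so Lemma \ref{poly} gives (b).

If $W$ consists of $z$ and its neighbours, then $M(z,z')=-1$ for $z'\sim z$. The numerator in Cramer's rule for $G(z,z')$ therefore has a coefficient $\pm1$, which gives (a).

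Finally delete $z$ and let $W$ be the set of its neighbours. Then $\beta_z=\langle\1,(V_W-M)^{-1}\1\rangle$. The polynomial $(\beta_z-v)\det(V_W-M)$ has the coefficients $-v$ and $1+vM(u,u)$, $u\in W$. One of them has modulus at least $1/(1+\|M\|)$, which gives (c).
\end{proof}

Integrating (c) against the variation of $\rho$ yields
\begin{equation}\label{osc}
\E_{B(z,2)}\sup_{|v-\beta_z|\le\eta}|\rho(v)-\rho(\beta_z)|\le C\eta^c .
\end{equation}
For $\operatorname{Im}\zeta>0$, the number $\frac1\pi\E\operatorname{Im}G(\zeta)(0,0)$ is the mean of the Poisson extension of $\rho$ at $V_0-1/G(\zeta)(0,0)$. As $\zeta\to0$, this point tends to $\beta_0$ in probability by Lemma \ref{local}. By (c), $\rho$ is almost surely continuous at $\beta_0$. The same applies at every energy in $I_0$. Thus the density of states is continuous on $I_0$, and
\begin{equation}\label{dos}
\n=\E\rho(\beta_0).
\end{equation}

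\section{Results for shrinking spectral windows}
Let $h=e^{-L}$ be small, $\ell=\lceil L^2\rceil$ and $\eps=L^{-4d-8}$. Let $\T$ be the torus of side $2\ell+1$, identified with $B(0,\ell)$. With $\Psi=(E-E')^{-2}\mathsf M$, we have
\[
\bar\sigma(h)=\tfrac\pi h\Psi(F_h),\qquad F_h(E,E')=(E'-E)\1_{E\le0<E'\le E+h}.
\]

\subsection{Relating the functional calculi on the lattice and the torus}
Fix $0\le f\in C_c^\infty((-1,1))$ with $\sum_{m\in\Z}f(\cdot-m)=1$, and put $f_m(E)=f(E/(\eps h)-m)$. Call $F=\sum c_{mm'}f_m\otimes f_{m'}$ \emph{admissible} if $0\le c_{mm'}\le2h$ and $F$ is supported in $\{|E|,|E'|\le2h,\ E'-E\ge\eps h\}$. Then $F\le2h$ and $|\nabla F|\le C/\eps$. For $q:\T\to\R$ put
\[
\D(q)=-\tfrac12\sum_{z,z'}(z-z')_1^2\,q(z)q(z'),\qquad\text{so that }|\D(q)|\le\ell^2\|q\|_1^2 .
\]

\begin{lem}\label{transfer}
For admissible $F$, in terms of the eigenpairs of $H_\T$,
\[
\Psi(F)=\tfrac12\sum_{y\in\T\setminus\{0\}}\E\,\Xi_y+\mathrm O(h^\infty),\qquad\Xi_y=\sum_{j,k}F(E_j,E_k)\D(\psi_j\psi_k)\Delta_{jk}(0,y).
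\]
\end{lem}
\begin{proof}
For real polynomials $g_1,g_2$, Leibniz' rule for $[g_i(H),X_1]$ gives
\[
\sum_yy_1^2\,\E\,g_1(H)(0,y)g_2(H)(0,y)=\int\frac{(g_1(E)-g_1(E'))(g_2(E)-g_2(E'))}{(E-E')^2}\,d\mathsf M .
\]
This extends to $C^1$ functions by approximation. For disjoint supports the right side is $-2\Psi(g_1\otimes g_2)$.

Let $g$ be one of the $\mathrm O(1/\eps)$ relevant functions $f_m$. Put $\tilde g(E+i\eta)=(g(E)+i\eta g'(E))\vartheta(\eta)$, where $\vartheta:\R\to[0,1]$ is smooth, equals $1$ on $[-1,1]$, and vanishes outside $(-2,2)$. The Helffer--Sj\"ostrand formula \cite[Thm.\ 8.1]{DS} reads
\[
g(H)=\frac1\pi\int\bar\partial\tilde g(\zeta)(H-\zeta)^{-1}d^2\zeta,\qquad|\bar\partial\tilde g(\zeta)|\le C(\eps h)^{-2}|\operatorname{Im}\zeta| .
\]
Resolvents are bounded by $1/|\operatorname{Im}\zeta|$. So Lemma \ref{local} gives
\[
\E|(g(H)-g(H_\T))(0,y)|\le Ch^{-3}e^{-c\ell}\quad(y\in\T),\qquad\E|g(H)(0,y)|\le Ch^{-3}e^{-c|y|}.
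\]
Since $e^{-c\ell}=\mathrm O(h^\infty)$, translation invariance on $\T$ yields
\[
\Psi(F)=|\T|^{-1}\,\E\sum_{j,k}F(E_j,E_k)\D(\psi_j\psi_k)+\mathrm O(h^\infty).
\]
Insert $1=\frac12\sum_{x,y}\Delta_{jk}(x,y)$ and use translation invariance again. This is legitimate because the spectrum of $H_\T$ is almost surely simple.
\end{proof}

\subsection{Resonating pairs}
The number $e^{-S_y}$ defined next is the tunnelling amplitude between $0$ and $y$. For $p\in\{0,2\}$ put
\[
S_y=T(0,y)+\xi_0+\xi_y,\qquad w_y=\rho(\beta_0)\rho(\beta_y),\qquad\m_p(J)=\sum_yy_1^p\,\E[w_y\1_{S_y\in J}].
\]
Let $\Phi(u)=u^2(1-4u^2)_+^{1/2}$ and $\phi(s)=\Phi(e^{-s})$. Then $\int\phi=\frac1{12}$.

\begin{thm}\label{pairs}
As $L\to\infty$,
\[
\frac{\bar\sigma(h)}{\pi h^2}=\int\phi(s-L)\,d\m_2(s)+\mathrm O(L^{5/4})\int\phi(s-L)\,d\m_0(s)+\mathrm O(L^{1+d/2}).
\]
\end{thm}
\begin{proof}
We reduce to admissible functions, discard rare configurations, diagonalize a $2\times2$ matrix, and integrate over $V_0,V_y$. Below, $\eta$ denotes any quantity of size $\mathrm O(L^{-\infty})$, and $\lambda=\log^2L$.

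\step0 By Lemma \ref{transfer} and \eqref{minami}, admissible functions satisfy $\Psi(F)\le Ch^3L^{2d+4}$. One of them dominates $F_h-F_{h/2}$. Summing dyadically gives $\Psi(F_h)\le Ch^3L^{2d+4}$, and hence $\Psi(F_{10\eps h})=\mathrm O(h^3)$. Let $c_{mm'}$ be the infimum, or the supremum, of $F_h-F_{10\eps h}$ on the support of $f_m\otimes f_{m'}$. This gives an admissible minorant and an admissible majorant. It suffices to evaluate $\Psi(F)$ for these two functions.

\step1 Fix $y$ and apply \eqref{schur} on $\T$ with $W=\{0,y\}$. Let $\mathcal G$ be the event that $\|G_{\T\setminus W}\|\le e^\lambda$ and
\[
|u_x(z)|\le e^{-c|z-x|}\qquad\text{for }x\in W,\ |z-x|\ge L^{1/4}.
\]
It does not depend on $V_W$. It holds w.o.p.\ in $L$ by \eqref{apriori}, \eqref{decay} and the identity
\[
u_0=\det(V_W-M)\,\big(G_\T(y,y)G_\T\delta_0-G_\T(0,y)G_\T\delta_y\big),
\]
together with its analogue for $u_y$. By \eqref{minami}, the complement of $\mathcal G$ contributes $h^3\eta$ to $\E\,\Xi_y$.

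On $\mathcal G$ we have $\|U(E)-U\|\le Che^{2\lambda}$ for $|E|\le3h$. An eigenfunction with such an energy equals $U(E)(\psi|_W)$. If $|y|\le L^{1/2}$, it is therefore supported in $B(0,2L^{1/2})$ up to an error $\eta$, and $|\D(\psi_j\psi_k)|\le CL$. By \eqref{minami}, these $y$ contribute $\mathrm O(h^3L^{1+d/2})$ in total.

\step2 Let $|y|>L^{1/2}$ and assume $\mathcal G$. Put $N_x=\|u_x\|\in[1,Ce^\lambda]$, $\varphi_x=u_x/N_x$ and $N=\operatorname{diag}(N_0,N_y)$. Then $\|\varphi_0\varphi_y\|_1=\eta$. Define
\[
\mathsf h(E)=N^{-1}(V_W-M(E))N^{-1},\qquad\mathsf h=\mathsf h(0)=\begin{pmatrix}v_0&\tau\\\tau&v_y\end{pmatrix}.
\]
Let $e_-\le e_+$ be the eigenvalues of $\mathsf h$, and $\omega=e_+-e_-$. By \eqref{schur}, $\mathsf h'(E)=-1+\eta$ for $|E|\le3h$. So both eigenvalues of $\mathsf h(E)$ decrease with slope $-1+\eta$. Their zeros are the eigenvalues of $H_\T$ in $[-3h,3h]$, with eigenfunctions $U(E)N^{-1}a$, $a\in\ker\mathsf h(E)$.

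Suppose that $F(e_-,e_+)\neq0$ or that some $F(E_j,E_k)\ne0$. Then there are exactly two such eigenvalues, namely $e_\pm+h\eta$. Moreover $\|\mathsf h\|\le3h$ and $\omega\ge\eps h/2$. Because of this gap, the unit null vectors are within $\eta$ of the eigenvectors of $\mathsf h$. Thus the two eigenfunctions satisfy
\[
\psi_-\psi_+=\pm\frac\tau\omega(\varphi_0^2-\varphi_y^2)+\eta\quad\text{in }\ell^1,\qquad\Delta_{-+}(0,y)=\frac{1+\eta}{N_0^2N_y^2}.
\]
With $d_y=\D(\varphi_0^2-\varphi_y^2)=y_1^2+\mathrm O(|y|L^{1/4})$, we conclude in all cases that
\[
\Xi_y=\frac{\1_{\|\mathsf h\|\le3h}}{N_0^2N_y^2}\Big(F(e_-,e_+)\frac{\tau^2}{\omega^2}d_y+h\eta\Big).
\]

\step3 We have $V_x=M(x,x)+N_x^2v_x$, while $\tau$, $d_y$ and $N$ do not depend on $V_W$. The Jacobian cancels the prefactor, so
\[
\E_W\Xi_y=d_y\iint F(e_-,e_+)\frac{\tau^2}{\omega^2}\prod_{x\in W}\rho\big(M(x,x)+N_x^2v_x\big)\,dv_0\,dv_y+h^3\eta .
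\]
For fixed $u=v_0-v_y$, the condition $e_-\le0<e_+$ confines $(v_0+v_y)/2$ to an interval of length $\omega=(u^2+4\tau^2)^{1/2}$. Hence
\[
\iint F_h(e_-,e_+)\frac{\tau^2}{\omega^2}\,dv_0\,dv_y=\tau^2\int\1_{\omega\le h}\,du=2h^3\Phi(\tau/h).
\]
The function $F$ differs from $F_h$ by $\mathrm O(\eps h)$, except where $e_+$, $e_-$ or $\omega-h$ is $\mathrm O(\eps h)$. Within $\|\mathsf h\|\le3h$ this set has area $\mathrm O(\sqrt\eps h^2)$. After summation over $y$, replacing $F$ by $F_h$ thus costs $\mathrm O(\ell^{d+2}\sqrt\eps h^3)=\mathrm O(h^3)$.

On $\mathcal G$ we have $|\tau|\le|(Au_y)(0)|\le Ce^{-c|y|}$. So the sites with $|y|>C_0L$ are negligible if $C_0$ is large. By \eqref{decay} they are also negligible on the right side of the theorem, where the sites with $|y|\le L^{1/2}$ are absorbed by the error terms.

Let $L^{1/2}<|y|\le C_0L$. Regard $\E_W\Xi_y$ as a random variable on the full probability space. By Lemmas \ref{local} and \ref{tails}, w.o.p.\ we have for $x\in W$
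\[
\|G_\T\delta_x-G\delta_x\|\le e^{-c\ell},\quad\|G\delta_x\|\le e^\lambda,\quad|G(x,x)|\ge e^{-\lambda},\quad|G(0,y)|\le e^{-c\sqrt L}.
\]
Inverting the block of $G_\T$ on $W$ then gives
\[
M(x,x)=\beta_x+\eta,\qquad u_x=G\delta_x/G(x,x)+\eta,\qquad|\tau|=(1+\eta)e^{-S_y}+\mathrm O(h^2).
\]
Now $N_x^2v_x=\eta$ on the domain of integration, and $\Phi$ is H\"older continuous with compact support. By \eqref{osc}, the site $y$ therefore contributes
\[
h^3\big(y_1^2+\mathrm O(L^{5/4})\big)\,\E[w_y\phi(S_y-L)]+h^3\eta
\]
to $\Psi(F_h)$. Summation over $y$ finishes the proof.
\end{proof}

\section{Results for $\Z^d$}
\subsection{Technical preparations}
If $W$ is finite, $x\in W$ and $y\notin W$, then Green's formula gives
\begin{equation}\label{green}
G(x,y)=\sum_{u\in W,\ u'\notin W,\ u\sim u'}\big(G(x,u')G(u,y)-G(x,u)G(u',y)\big).
\end{equation}
This replaces the geodesics of first-passage percolation, and Lemma \ref{tails}(b) replaces the triangle inequality.

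\begin{prop}\label{shape}
The function $\gamma$ is well defined and extends to a norm. There is $\theta\in(0,\frac12)$ such that $|T(0,y)-\gamma(y)|\le n^{1-\theta}$ for all $|y|\le n$, w.o.p.\ in $n$.
\end{prop}
\begin{proof}
Put $g(y)=\E\,T(0,y)$. By Lemma \ref{tails} and \eqref{decay},
\[
\E\,T(0,y)^2\le C\langle y\rangle^2,\qquad g(y)\ge c|y|-C,\qquad g(y+z)\le g(y)+g(z)+C .
\]
As $g$ is even, Fekete's lemma shows that $\gamma$ exists, extends to a norm, and satisfies $\gamma\le g+C$.

Let $\lambda=\log^2n$. W.o.p., all $x,y,z\in B(0,n^2+1)$ satisfy
\begin{equation}\label{metric}
c|x-y|-\lambda\le T(x,y)\le C\lambda\langle x-y\rangle,\qquad T(x,y)\le T(x,z)+T(z,y)+\lambda .
\end{equation}
By \eqref{green}, each $W\subset B(0,n^2)$ with $x\in W$, $y\notin W$ then has a point $z\in\partial W$ with
\begin{equation}\label{geod}
T(x,z)+T(z,y)\le T(x,y)+C\lambda .
\end{equation}

\step1 We compare $T$ with $g$. Let $r=\lceil n^{1/(20d+20)}\rceil$. For $|x-x'|\le r$ let $\mathsf t(x,x')$ be $-\log|G_{B(x,r^2)}(x,x')|$, truncated to $[0,r^2]$. By Lemma \ref{local} and \eqref{metric}, $|\mathsf t-T|\le2\lambda$ on $B(0,n^2)$ w.o.p. Let $\widetilde T$ be the minimum of $\sum\mathsf t(x_i,x_{i+1})$ over chains from $0$ to $y$ with at most $m=C_1\lambda n/r$ steps of length at most $r$.

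By \eqref{metric}, $T(0,y)\le\widetilde T+Cm\lambda$. Conversely, as long as $|x_i-y|>r$, choose $x_{i+1}\in\partial B(x_i,r)$ by \eqref{geod}. Each step lowers $T(x_i,y)$ by at least $cr/2$, so at most $m$ steps occur if $C_1$ is large. Hence $|T(0,y)-\widetilde T|\le Cm\lambda$ w.o.p.

A minimizing chain can be taken without repetitions. So \eqref{tal} applies to $\widetilde T$ with $a_z=r^2\#\{i:|x_i-z|\le r^2\}$ and $\varsigma^2\le Cr^{4d+4}m\le n^{5/4}$. Take $t=n^{3/4}$, and use the second moment bound to pass from the median to the mean. We obtain $\delta\in(0,1)$ such that $|T(0,y)-g(y)|\le n^{1-\delta}$ w.o.p.

\step2 We compare $g$ with $\gamma$. Let $\K_s=\{y\in\Z^d:g(y)\le s\}$, with $s$ large. For $y\in\K_s\setminus\K_{s/2}$, apply \eqref{geod} with $W=\K_{s/2}$ and $n=Cs$, in a configuration where Step 1 holds for all relevant pairs. This gives $z\in\partial\K_{s/2}$ with $g(y-z)\le s/2+C_2s^{1-\delta}$. Therefore
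\[
\K_s\subset2\operatorname{conv}\K_{s/2+C_2s^{1-\delta}} .
\]
Let $s_0=t$ be large and $s_{k+1}=2s_k-4C_2s_k^{1-\delta}$. By induction, $2^{-k}\K_{s_k}\subset\operatorname{conv}\K_t$. Also $2^{-k}s_k\to t'\ge t-Ct^{1-\delta}$. Every point of $\K$ is a limit of points of $s_k^{-1}\K_{s_k}$, so $t'\K\subset\operatorname{conv}\K_t$.

By Carath\'eodory's theorem, $y=\sum_{i=0}^d\lambda_iz_i$ with $z_i\in\K_t$, $\lambda_i\ge0$ and $\sum\lambda_i=\gamma(y)/t'$. Rounding the $\lambda_i$ down gives $g(y)\le\gamma(y)(t+C)/t'+Ct$. With $t=\sqrt n$ we get $g(y)\le\gamma(y)+Cn^{1-\delta/2}$. Take $\theta=\delta/3$.
\end{proof}

Resampling a few sites changes $T(0,y)$ only a little. So a rare local event stays rare when $T(0,y)$ is prescribed.

\begin{lem}\label{dec}
Let $|W|\le k$ and $T=T(0,y)$. Let $T'$ be obtained from $T$ by resampling $V_W$. Then $\PP_W(|T-T'|>t)\le Ce^{-ct/k^2}$. If $\PP_W(\mathcal E)\le p$, then for all $L$ and $R\ge1$
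\[
\PP(\mathcal E,\ |T-L|\le R)\le C\sqrt p\ \E\,e^{-c|T-L|/(R+k^2)} .
\]
\end{lem}
\begin{proof}
In a cube, the Green function is a quotient of two polynomials in $V_W$ as in Lemma \ref{poly}. This gives the bound $\min(1,Cke^{-t/4k})\le Ce^{-t/4k^2}$, which survives the limit. The same bound then holds for $T-m$, where $m$ is a $\PP_W$-median of $T$. By the Cauchy--Schwarz inequality,
\[
\PP_W(\mathcal E,\ |T-L|\le R)\le C\sqrt p\,e^{-c|m-L|/(R+k^2)} .
\]
Finally, $|T-m|\le Ck^2$ with $\PP_W$-probability at least $\frac12$.
\end{proof}

\subsection{Renewal estimates}
Let $\iota\in\{0,1\}$ and $\chi(y)=1+\iota y_1^2/L^2$. On pairs $(y,V)$ consider the measure
\[
\Q=L^{1-d}\sum_y\chi(y)\,\delta_y\otimes\PP .
\]
Under $\Q$ we abbreviate $T=T(0,y)$, $S=S_y$ and $w=w_y$. Put $\mu_\iota=d|\K|+\iota(d+2)\int_\K y_1^2\,dy$ and $\alpha=\theta/4$. For an interval $J$, let $J^{e}$ be $J$ lengthened by $e$ at both ends, or shortened if $e<0$. All estimates are uniform for large $L$.

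\begin{prop}\label{ren}
Let $1\le R\le L^{1/2}$. If $J\subset[L-2R,L+2R]$ is an interval with $|J|\ge R$, then
\[
\Q(T\in J)=|J|\big(\mu_\iota+\mathrm O(R^{-\alpha})\big).
\]
Moreover, if $|W_y|\le k$ and $\PP_{W_y}(\mathcal E_y)\le p$ for all $y$, then for every $R\ge1$
\begin{equation}\label{rare}
\Q(\mathcal E_y,\ |T-L|\le R)\le C\sqrt p\,(R+k^2)^{d+2}.
\end{equation}
\end{prop}
\begin{proof}
The averages $\mathrm{av}(J)=\Q(T\in J)/|J|$ are known for long intervals. We show that they almost decrease from left to right, and then trap a short interval between two long ones.

\step0 Let $R_0$ be a large constant, on which the constants $C$ below do not depend. Put
\[
\q=\sup_{R\ge R_0}R^{-d-2}\,\Q(|T-L|\le R).
\]
By \eqref{decay}, $\Q(|T-L|\le R)\le CL(1+R/L)^{d+2}$. Thus $\q<\infty$, and the values $R\ge L^{1/2}$ contribute at most $C$ to the supremum. By Lemma \ref{dec}, \eqref{rare} holds for $R\ge R_0$ with an extra factor $\q$.

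Proposition \ref{shape} and \eqref{decay} give $\Q(T\le s)=L^{1-d}\int_{s\K}\chi+\mathrm O(L^{1-\theta})$ for $L/2\le s\le2L$. With $R_*=L^{1-\theta/2}$ it follows that
\begin{equation}\label{top}
\mathrm{av}(J)=\mu_\iota+\mathrm O(L^{-\theta/2})\quad\text{if }J\subset[L-4R_*,L+4R_*],\ |J|\ge R_*/2 .
\end{equation}

\step1 Call $y$ \emph{$r$-typical} if all $z$ with $\gamma(z-y)\le4r$ satisfy
\[
|T(z,y)-\gamma(z-y)|\le C_3r^{1-\theta},\qquad T(0,y)\le T(0,z)+T(z,y)+r^{1-\theta}.
\]
By Proposition \ref{shape} and Lemma \ref{local}, the first condition holds w.o.p.\ with $G_{B(y,r^2)}$ in place of $G$. That is a local event. The conditional forms of Lemmas \ref{local} and \ref{tails}(b) now show that $y$ is atypical with $\PP_{B(y,r^2+1)}$-probability $\mathrm O(r^{-\infty})$. Hence
\begin{equation}\label{atyp}
\Q(y\text{ is not $r$-typical},\ |T-L|\le7r)\le C\q/r\qquad(r\ge R_0).
\end{equation}

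Let $R_0\le R\le R_*$. Put $r=R^{1+\alpha}$, $e=R^{1-\alpha}$ and $t=L-r$. Then $r/L\le R^{-\alpha}$ and $r^{1-\theta}\le R^{-2\alpha}e$. The set $\mathcal A=\{z:T(0,z)\le t\}$ is almost surely finite. For $x\in\R^d$ let $D(x)=\min_{z\in\mathcal A}\gamma(x-z)$. We claim that, outside a set of $\Q$-measure $C(\q+1)/R$,
\begin{equation}\label{huy}
0<T-t\le2r\ \text{ or }\ 0<D(y)\le2r\quad\Longrightarrow\quad|T-t-D(y)|\le e .
\end{equation}
In both cases $T>t$. If $D(y)\le2r$ and $T-t\in(3r_k,6r_k]$, where $r_k=2^kr$ and $k\ge0$, then $y$ is not $r_k$-typical. By \eqref{atyp} we may therefore assume that $T-t\le3r$, and then that $y$ is $r$-typical. By Proposition \ref{shape} we may also assume $\gamma(y)>4r$, at a cost $\mathrm O(L^{-\infty})$.

Apply \eqref{green} to $\{z:\gamma(z-y)\le T-t+e/2\}$, which contains $y$ but not $0$. Some boundary edge $\{z,z'\}$ satisfies $T(0,z)+T(z',y)\le T+C\log r$. Typicality gives $T(z',y)\ge T-t+e/4$. Hence $z\in\mathcal A$, and $D(y)\le T-t+e$. Typicality, applied to a nearest point of $\mathcal A$, gives $T\le t+D(y)+e$. This proves \eqref{huy}.

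\step2 Suppose $\mathcal A\neq\emptyset$, and let $\mathsf p(x)$ be the lexicographically first point of $\mathcal A$ that realizes $D(x)$. By the triangle inequality, each cell $\{\mathsf p=z\}$ is star-shaped about $z$. Polar coordinates for $\gamma$ in each cell give
\[
\int\chi(\mathsf p(x))\1_{D(x)\in I}\,dx=\int_Is^{d-1}a(s)\,ds\qquad\text{with $a$ nonincreasing}.
\]
On $\{D\le2r\}$ we have $\chi\circ\mathsf p=(1+\mathrm O(r/L))\chi$. On a unit cube, $D$ varies by at most $C$. On $[r-5R,r+5R]$, the factor $s^{d-1}$ is constant up to $1+\mathrm O(R/r)$.

Let $J,J'\subset[L-4R,L+4R]$ have length at least $R$, with $J$ to the left of $J'$. Then $J^{-e-C}$ lies to the left of $J'^{\,e+C}$. So in every configuration
\[
\frac1{|J'|}\sum_y\chi(y)\1_{t+D(y)\in J'^{\,e}}\le\frac{1+CR^{-\alpha}}{|J|}\sum_y\chi(y)\1_{t+D(y)\in J^{-e}} .
\]
Taking expectations and using \eqref{huy} on both sides, we obtain
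\begin{equation}\label{mono}
\mathrm{av}(J')\le(1+CR^{-\alpha})\,\mathrm{av}(J)+C(\q+1)R^{-2}.
\end{equation}

\step3 Let $J$ be as in the statement, with $R\ge R_0$. Put $J_k=[L-2^{k+1}R,L-2^kR)$. Apply \eqref{mono} to $(J_1,J)$ at scale $R$, and to $(J_{k+1},J_k)$ at scale $2^kR$, until \eqref{top} applies. The errors are summable, so
\[
\mathrm{av}(J)\le\mu_\iota+CR^{-\alpha}+C\q R^{-2}.
\]
For $J=[L-R,L+R]$ this gives $\q\le C+C\q/R_0^2$. Fixing $R_0$ large, we get $\q\le C$. This proves \eqref{rare} and the upper bound. The mirror images of the $J_k$ to the right of $L$ give the lower bound. For $R<R_0$ only boundedness is claimed, and it follows from $\q\le C$.
\end{proof}

It remains to include the weights. Let $\mathcal E_{x,k}$ be the event that one of the following fails:
\begin{gather*}
\|G_{B(x,k)}\delta_x\|\le e^{\sqrt k},\qquad\min_{u\sim x}|G_{B(x,k)}(x,u)|\ge e^{-\sqrt k},\\
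\|(G_{B(x,k+1)}-G_{B(x,k)})\delta_x\|\le e^{-ck}.
\end{gather*}
It depends only on the potential in $B(x,k+1)$. By \eqref{apriori} and Lemmas \ref{local} and \ref{tails}, its probability is at most $Ce^{-c\sqrt k}$. Let $k_x$ be the largest $k\ge1$ for which it occurs, or $0$ if there is none. Then
\begin{equation}\label{radius}
\|G\delta_x-G_{B(x,k)}\delta_x\|\le Ce^{-ck}\quad(k>k_x),\qquad|\xi_x|\le k_x+C .
\end{equation}
Define $\beta_x^r$ and $\xi_x^r$ like $\beta_x$ and $\xi_x$, but with $G_{B(x,r)}$, and truncate $\xi_x^r$ to $[-r,r]$. Put $w^r=\rho(\beta^r_0)\rho(\beta^r_y)$ and $\xi^r=\xi_0^r+\xi_y^r$.

\begin{lem}\label{approx}
For $R\ge1$ and large $r$,
\[
\Q\big(\min(|S-L|,|T-L|)\le R,\ \ |S-T-\xi^r|+|w-w^r|>e^{-cr}\big)=R^{d+2}\,\mathrm O(r^{-\infty}).
\]
\end{lem}
\begin{proof}
If $k=\max(k_0,k_y)\ge r$, then $\mathcal E_{0,k}\cup\mathcal E_{y,k}$ occurs and $|T-L|\le R+2k+C$. Sum \eqref{rare} over these $k$. Otherwise \eqref{radius} bounds $S-T-\xi^r$, and $|T-L|\le R+3r$. By Lemma \ref{local}, Lemma \ref{tails}(a) and \eqref{osc}, the event $|\rho(\beta_x)-\rho(\beta^r_x)|>e^{-cr}$ has $\PP_{B(x,r+1)}$-probability at most $Ce^{-cr}$. Apply \eqref{rare} once more.
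\end{proof}

\begin{prop}\label{weighted}
For $1\le R\le L^{1/2}$,
\[
\m_0([L,L+1])\le CL^{d-1},\qquad\m_2([L,L+R])=RL^{d+1}\big(\tfrac{12}\pi\kappa+\mathrm O(R^{-\alpha})\big).
\]
\end{prop}
\begin{proof}
We may assume that $R$ is large. Let $J=[L,L+R]$ and $r=\lceil R^{1/(10d)}\rceil$. Let $T'$ be obtained by resampling the potential in $B(0,r)\cup B(y,r)$. Use Lemmas \ref{dec} and \ref{approx}, \eqref{rare}, and the symmetry between $T$ and $T'$. They show that, outside a set of measure $\mathrm O(R^{-\infty})$, we have $|S-T'|\le2\sqrt R$ and $|w-w^r|\le e^{-cr}$ whenever $S$ or $T'$ lies in $J$. Up to $\mathrm O(1)$, the integral $\int_{S\in J}w\,d\Q$ thus lies between the integrals of $w^r$ over $\{T'\in J^{\pm2\sqrt R}\}$.

For fixed $y$, $w^r$ is independent of $T'$. By \eqref{dos} its mean is $\n^2+\mathrm O(e^{-cr})$ if $|y|>2r$. The other $y$ are negligible by Proposition \ref{shape}. So Proposition \ref{ren} gives
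\[
\int_{S\in J}w\,d\Q=R\big(\n^2\mu_\iota+\mathrm O(R^{-\alpha})\big).
\]
The case $\iota=0$ bounds $\m_0$. The difference of the two cases is the formula for $\m_2$.
\end{proof}

\subsection{Conductivity estimates}
\begin{thm}\label{main}
Put $\mathsf s(L)=e^{2L}L^{-d-1}\bar\sigma(e^{-L})$. For all large $L$ we have $\mathsf s(L)\le C$, and $\mathsf s(L)\ge c$ if $\n>0$. Moreover,
\[
\frac1R\int_L^{L+R}\mathsf s(t)\,dt=\kappa+\mathrm O(R^{-\alpha})\qquad(1\le R\le L^{1/2}).
\]
\end{thm}
\begin{proof}
We have $0\le\phi(s)\le e^{-2s}\1_{s>0}$. Theorem \ref{pairs} and Proposition \ref{weighted} therefore give
\begin{equation}\label{final}
\mathsf s(L)=\pi L^{-d-1}\int\phi(s-L)\,d\m_2(s)+\mathrm O(L^{-1/2})\le C .
\end{equation}
If $\n>0$, fix $R$ so large that $\m_2([L+1,L+1+R])\ge\kappa RL^{d+1}$. Since $\phi$ is bounded below on $[1,R+1]$, the lower bound follows. Finally, Fubini's theorem gives
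\[
\int_L^{L+R}\!\!\int\phi(s-t)\,d\m_2(s)\,dt=\tfrac1{12}\m_2([L,L+R])+\mathrm O(L^{d+1}),
\]
which proves the last claim.
\end{proof}

\section{Results for $\Z^2$}\label{sec:plane}
Let $d=2$ and $\psi=G\delta_0$. We shall multiply $\psi$ by a slowly varying factor and adjust the potential accordingly. This is singular at resonances, near zeros of $\psi$, and at jumps of $\rho$. We first show that such sites form small clusters.

\subsection{Technical preparations}
Fix parameters $a,b>0$ and $\delta\in(0,1)$. As $\rho$ is Riemann integrable, there is $\tilde\rho\in C_c^\infty(\R)$ with $\tilde\rho^2\le\rho$ and $\int\tilde\rho^2\ge1-\delta$, such that $\rho$ is bounded away from zero on $\operatorname{supp}\tilde\rho$. With $\vartheta$ as in the proof of Lemma \ref{transfer}, put
\begin{gather*}
\mathsf N_z=\|G\delta_z\|^2,\qquad\mathsf R_z=\sum_{u\sim z}\frac{\psi(u)^2}{\psi(z)^2},\\
q_z=\tilde\rho(V_z)\vartheta(\mathsf N_z/a)\vartheta(\mathsf R_z/b),\qquad p_z=(1-\delta)\frac{q_z^2}{\rho(V_z)}.
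\end{gather*}
Enlarge $\PP$ by independent variables $\upsilon_z$, uniform on $[0,1]$. Call $z$ \emph{good} if $\upsilon_z\le p_z$, and \emph{bad} otherwise. Given a set $\B$ of sites, the edges with an endpoint in $\B$ divide $\Z^2$ into clusters $\mathcal C(z)$. Let $\varrho_z\ge1$ be the largest distance from $z$ to a point in the cluster of $z$ or of a neighbour of $z$. It increases with $\B$.

\begin{lem}\label{perc}
The parameters can be chosen such that, if $\B$ is the set of all bad sites,
\[
\int_{|T-L|\le K}(\varrho_{y+v}+k_{y+v})^{30}\,d\Q\le C_K\qquad\text{for all }v\in\Z^2,\ K\ge1 .
\]
\end{lem}
\begin{proof}
The bound for $k_{y+v}$ follows from \eqref{rare}. Fix a large integer $j_0$; the constants $C,c$ will not depend on it. Call $z$ \emph{regular} if $k_u<j_0$ for all $u\in B(z,1)$. By \eqref{radius}, regular sites satisfy $\mathsf N_z\le a:=4e^{2\sqrt{j_0}}$. So each bad site $z$ has one of the following \emph{causes}, with a radius $j\ge j_0$:
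\begin{enumerate}
\item $\mathcal E_{u,j}$ occurs for some $u\in B(z,1)$;
\item $j=j_0$ and $\upsilon_z>(1-\delta)\tilde\rho(V_z)^2/\rho(V_z)$;
\item $j=j_0$, $z$ is regular, and $|\psi(z)/\psi(u)|\le2b^{-1/2}$ for some $u\sim z$.
\end{enumerate}

\step1 Prescribe causes at sites $z_i$ with radii $j_i$, such that the cubes $B(z_i,j_i+2)$ are disjoint. Let $W$ be their union. We claim that, for $\delta$ and $1/b$ small in terms of $j_0$,
\begin{equation}\label{joint}
\PP_W(\text{all these causes occur})\le\prod_iCe^{-c\sqrt{j_i}} .
\end{equation}
Causes of types (1) and (2) are independent, and type (2) has probability at most $2\delta$. By the Cauchy--Schwarz inequality it suffices to treat $m$ causes of type (3).

Fix the neighbours $u_i$ and put $f_i=\psi(z_i)/\psi(u_i)$. Then
\[
\frac{\partial f_i}{\partial V_{u_k}}=-\Gamma_{ik}\frac{\psi(u_k)}{\psi(u_i)},\qquad\Gamma_{ik}=G(z_i,u_k)-f_iG(u_i,u_k).
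\]
So the Jacobian of $(V_{u_k})\mapsto(f_i)$ has modulus $|\det\Gamma|$. On our event, \eqref{radius} gives $|\Gamma_{ii}|\ge\frac13e^{-\sqrt{j_0}}$ for large $b$, and $\sum_{k\ne i}|\Gamma_{ik}|\le Ce^{-cj_0}$. By Gershgorin's theorem, $|\det\Gamma|\ge(\frac14e^{-\sqrt{j_0}})^m$.

The map is also injective on the event. Indeed, if $V$ and $V'$ differ only at the $u_k$, then $\psi'-\psi=\sum c_kG\delta_{u_k}$ with $c_k=(V_{u_k}-V'_{u_k})\psi'(u_k)$. Equality of the $f_i$ gives $\Gamma c=0$, and hence $V=V'$. Changing variables, we bound the probability by $(Ce^{\sqrt{j_0}}b^{-1/2})^m$. This proves \eqref{joint}.

\step2 Let $z=y+v$ and $\varrho_z\ge10$. There is a sequence of bad sites, with steps at most $2$, from $B(z,2)$ to distance at least $\varrho_z-1$ from $z$. Assign a cause to each of them. Going through their cubes by decreasing radius, keep each cube that is disjoint from those already kept. The doubles of the kept cubes cover the sequence. Hence there is a chain of disjoint kept cubes with
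\[
|z_1-z|\le4j_1,\qquad|z_{i+1}-z_i|\le4(j_i+j_{i+1}),\qquad\varrho_z\le C\textstyle\sum j_i\le C\prod j_i .
\]
For given radii there are at most $\prod Cj_i^4$ choices of positions and types. By \eqref{rare} and \eqref{joint}, the integral of $\varrho_z^{30}$ is at most
\[
C_K\sum_{m\ge0}\Big(\sum_{j\ge j_0}Cj^Ce^{-c\sqrt j}\Big)^m,
\]
which is finite for large $j_0$.
\end{proof}

\subsection{The asymptotic formula}
\begin{thm}\label{plane}
If $d=2$, then $\mathsf s(L)\to\kappa$ as $L\to\infty$.
\end{thm}
\begin{proof}
We construct a flow that shifts $T$, bound the second logarithmic derivative of the probability density along it, and integrate by parts twice.

\step0 It suffices to prove that
\begin{equation}\label{goal}
\int w\,f'(S-L)\,d\Q\to0\qquad\text{for }f\in C_c^\infty(\R),\ \iota\in\{0,1\}.
\end{equation}
Indeed, the measures $L^{-3}\m_2(L+\cdot)$ are locally uniformly bounded by Proposition \ref{weighted}. By \eqref{goal}, each vague limit point is a multiple of Lebesgue measure. The same proposition identifies the multiple as $12\kappa/\pi$ and controls the tail in \eqref{final}. Hence $\mathsf s(L)\to12\kappa\int\phi=\kappa$.

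By Lemma \ref{approx} and Proposition \ref{ren}, replacing the integrand in \eqref{goal} by $Z=w^rf'(T+\xi^r-L)$ costs $\mathrm O(r^{-\infty})$. So we fix $r$ and prove $\int Z\,d\Q\to0$. From now on constants may depend on $f$, $r$ and the parameters of Lemma \ref{perc}. Note that $Z=0$ unless $|T-L|\le K_0$, for some constant $K_0$.

\step1 Let $R>r+2$ be a large integer and $W=B(y,3R^2)$. Let $\B$ be the set of bad sites in $W\setminus\partial W$. Discard those $y$ for which $W$ meets $B(0,r)$, and those $\B$ for which $\varrho_z>R^2$ for some $z\in W$. By Proposition \ref{shape} and Lemma \ref{perc}, this changes $\int Z\,d\Q$ by $\mathrm o(1)+\mathrm O(1/R)$. For the remaining $\B$ put
\[
\varphi_0(z)=\min\Big(1,\Big(2-\frac{\log\langle z-y\rangle}{\log R}\Big)_+\Big),\qquad\varphi(z)=\max_{\mathcal C(z)}\varphi_0 .
\]
Then $\varphi=1$ on $B(y,r+1)$ and $\varphi=0$ outside $B(y,2R^2)$. It is constant along every edge that meets $\B$. For $u\sim z$,
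\[
|\varphi(u)-\varphi(z)|\le\mathsf d_z:=\varrho_z^2\,\mathsf g(z),\qquad\mathsf g(z)=\frac{4\cdot\1_W(z)}{\langle z-y\rangle\log R},\qquad\|\mathsf g\|_2^2\le\frac C{\log R}.
\]
The last inequality is the reason for assuming $d=2$.

Freeze the potential outside $W$. By \eqref{schur}, $(V_W-M)\psi|_W=U^T\delta_0$. Thus $V_W\mapsto\psi|_W$ is a bijection up to null sets. On the event that the bad set equals $\B$, the law of $\psi|_W$ has the density
\[
\W=|\det(V_W-M)|\prod_{z\in\partial W}\rho(V_z)\prod_{z\in\B}\rho(V_z)(1-p_z)\prod_{z\in W\setminus(\partial W\cup\B)}(1-\delta)q_z^2
\]
with respect to $\prod_{z\in W}d\psi(z)/|\psi(z)|$. The flow $\psi\mapsto e^{s\varphi}\psi$ preserves this reference measure. We denote derivatives along it by dots.

The flow does not change $V$ on $\partial W$, and $V_z=-\sum_{u\sim z}\psi(u)/\psi(z)$ on $W\setminus\partial W$. So $V_z$ and $\mathsf R_z$ move only at good sites. The quantities $w^r$ and $\xi^r$ are constant, and $\dot T=-1$.

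\step2 We estimate $\ddot\LL$, where $\LL=\log\W$, on $\{\W>0\}$. There, good sites satisfy $\mathsf R_z\le2b$ and $\mathsf N_z\le2a$. Hence
\[
|\dot V_z|+|\dot{\mathsf R}_z|\le C\mathsf d_z,\qquad|\ddot V_z|+|\ddot{\mathsf R}_z|\le C\mathsf d_z^2 .
\]
Put $Y_z=(1+k_z)^3$ and $\varpi(x)=\langle x\rangle^{-3}$. If $\mathsf N_z,\mathsf N_u\le2a$, then \eqref{radius} and $\varpi*\varpi\le C\varpi$ give
\[
|G(z,x)|\le C\min(1,Y_z\varpi(z-x)),\qquad|G^2(z,u)|\le C\min(1,Y_zY_u\varpi(z-u))
\]
for all $x$, where $G^2(z,u)=\langle G\delta_z,G\delta_u\rangle$. Define
\[
\mathsf e_z=\sum_{u,u'}(Y_zY_uY_{u'})^2\,\varpi(z-u)\varpi(z-u')\,\mathsf d_u\mathsf d_{u'} .
\]
From $\dot G=-G\dot VG$ we compute
\begin{gather*}
\partial_s\log|\det(V_W-M)|=\operatorname{tr}G\dot V,\qquad\partial_s\operatorname{tr}G\dot V=\operatorname{tr}\big(G\ddot V-G\dot VG\dot V\big),\\
\dot{\mathsf N}_z=-2(G\dot VG^2)(z,z),\qquad\ddot{\mathsf N}_z=\big(4G\dot VG\dot VG^2+2G\dot VG^2\dot VG-2G\ddot VG^2\big)(z,z).
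\end{gather*}
The determinant thus contributes at most $C\sum_z\mathsf e_z$ to $|\ddot\LL|$. Also $\dot{\mathsf N}_z^2+|\ddot{\mathsf N}_z|\le C\mathsf e_z$ whenever $\mathsf N_z\le2a$. At a good site we obtain $\dot q_z^2+|\ddot q_z|\le C\mathsf e_z$, and $q_z^2\ge cp_z$. At a bad site only the factor $\vartheta(\mathsf N_z/a)$ moves, and $1-p_z\ge\delta$. Altogether,
\[
|\ddot\LL|\le C\sum_{z\in W\setminus\partial W}\mathsf e_z\big(1+\1_{z\text{ good}}/p_z\big).
\]
Given $V$, the sites are good independently, with probabilities $p_z$, and $\mathsf e_z$ increases with $\B$. So the conditional mean of $\mathsf e_z\1_{z\text{ good}}/p_z$ is at most that of $\mathsf e_z$. H\"older's inequality and Lemma \ref{perc} now give
\begin{equation}\label{cost}
\int_{|T-L|\le2K}|\ddot\LL|\,d\Q\le C_K\|\varpi*\mathsf g\|_2^2\le\frac{C_K}{\log R}.
\end{equation}
Here and below, integrals involving $\LL$ omit the discarded set.

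\step3 On an orbit of the flow, consider a maximal interval where $\W>0$. There $\operatorname{tr}G\dot V$ is bounded, so the determinant does not vanish at a finite endpoint. Hence $\W$ is the square of a smooth function up to such an endpoint, and $\W=\dot\W=0$ there. We may therefore integrate by parts without boundary terms. With $\Theta=\vartheta((T-L)/K)$ and $K\ge K_0$, we get
\begin{gather*}
\int Z\,\W\,ds=\int w^rf(T+\xi^r-L)\,\dot\LL\,\W\,ds,\\
\int\Theta^2\dot\LL^2\,\W\,ds=-\int\big(2\Theta\dot\Theta\dot\LL+\Theta^2\ddot\LL\big)\W\,ds .
\end{gather*}
The second identity implies $\int\Theta^2\dot\LL^2\W\le\int(4\dot\Theta^2+2\Theta^2|\ddot\LL|)\W$.

Now integrate over the orbits and the frozen variables, and sum over $\B$ and $y$. Proposition \ref{ren} gives $\int\dot\Theta^2d\Q\le C/K$ and $\Q(|T-L|\le K_0)\le C$. The Cauchy--Schwarz inequality and \eqref{cost} yield
\[
\limsup_{L\to\infty}\Big|\int Z\,d\Q\Big|\le\frac CR+C\Big(\frac1K+\frac{C_K}{\log R}\Big)^{1/2}.
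\]
Letting first $R\to\infty$ and then $K\to\infty$ completes the proof.
\end{proof}

\end{document}
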